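# A honeycomb theorem for two cell sizes: square–triangle foams minimize perimeter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the planar Kelvin problem for cells of two areas in the ratio 2/√3 − 1, for every mixture in which the small cells do not outnumber the large ones. Competitors need not be periodic, and their cells need not be convex or connected. Every edge-to-edge tiling by squares and equilateral triangles yields an optimal foam, so the minimizers include dodecagonal quasicrystals. We also prove that the (4;8) tiling of Nobili, Novaga and Paolini is optimal among all partitions for an open interval of area ratios. Their (3;9) tiling is never a local minimizer.

## 1. Introduction

A *cluster* E is a finite family of disjoint planar sets $E_i$ of finite area and perimeter, called *cells*. Its interface length is
$$\operatorname{Per}(E)=\tfrac12\Big(\sum_i\operatorname{Per}(E_i)+\operatorname{Per}\big(\textstyle\bigcup_iE_i\big)\Big).$$
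A *periodic tiling* **T** consists of the lattice translates of finitely many generators $E_i$. Its perimeter is $\operatorname{Per}(\mathbf T)=\frac12\sum_i\operatorname{Per}(E_i)$. A partition of the plane is a *local minimizer* if it cannot be shortened by any area-preserving modification inside a ball, however large [NNP, §4.3].

### Previous results

Hales [H] proved that the hexagonal honeycomb is optimal for equal areas. For unequal areas, the sharp results I know of restrict the competitors or change the energy.

- Fejes Tóth [FT] worked with convex cells.
- Nobili and Novaga [NN] treated a fixed number of cells per period, with almost equal areas.
- Nobili, Novaga and Paolini [NNP] found the optimal tilings with two cells per period, called (3;9), (4;8) and (6;6). They also treated the $\ell_1$-perimeter [NNP2].

Candidates for the unrestricted problem were compared numerically in [FoT, TGF]. The authors of [NNP, §4.3] pose this "Kelvin problem with unequal cells". They ask whether the (3;9) and (4;8) tilings are local minimizers when they beat two separate honeycombs.

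### The foams

Put $k=1-\sqrt3+\pi/3$. Given a small area $a$, let
$$A=1-a,\qquad r=\sqrt{a/k},\qquad c_0=2r\sin\tfrac{\pi}{12},\qquad \mu=2a+2\sqrt{ka}.$$
Four arcs of radius $r$ over the sides of a square of side $c_0$ bound a *curvilinear square*. It has area $a$ and angles of 120°.

Take an edge-to-edge tiling by unit squares and unit equilateral triangles. Join the centre of each tile to the midpoints of its sides. In each square, replace the middle of the resulting cross by a curvilinear square with vertices on the cross. The square lattice gives the (4;8) tiling, with perimeter $2A+\mu=2+2\sqrt{ka}$ per period.

A corner of a triangle contributes area $\sqrt3/12$ to a large cell, and a corner of a square contributes $A/4$. These contributions are proportional to the angles exactly when
$$a=a_*:=1-\tfrac{\sqrt3}{2}.$$
In that case all large cells have area $A=\sqrt3/2$, whatever the tiling. We call the result a *square–triangle foam*. Each triangle contains length $\sqrt3/2$ and accounts for half a large cell. Each square contains length $\sqrt3+\mu$ and accounts for one cell of each size.

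### New results

**Theorem 1.** *Let $a=a_*$, so that $A=\sqrt3/2$ and $\mu=0.678907\ldots$*

*(a) Every cluster with $N_L$ cells of area $A$ and $N_S$ cells of area $a$ satisfies*
$$\operatorname{Per}(E)\ge\sqrt3\,N_L+\mu N_S .$$
*If $N_S\le N_L$, the least perimeter is $\sqrt3N_L+\mu N_S+O(\sqrt{N_L})$.*

*(b) The same inequality holds for periodic tilings with any numbers $N_L,N_S$ of generators of these areas. Equality holds exactly for square–triangle foams.*

*(c) If every finite patch of a square–triangle tiling recurs with positive density, its foam is a local minimizer.*

Part (c) covers all periodic square–triangle tilings and the repetitive twelvefold quasiperiodic ones (see [BKS]). The case $N_S=0$ is the honeycomb theorem, which the proof does not use.

**Theorem 2.** *There is an open interval around $a_*$ such that, for $a$ in this interval, every cluster or periodic tiling with $N$ cells of area $a$ and $N$ cells of area $1-a$ has perimeter at least $N(2+2\sqrt{ka})$. The (4;8) tiling is the only periodic tiling attaining equality, and it is a local minimizer.*

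**Proposition 3.** *Whenever the (3;9) tiling is optimal among tilings with two cells per period, it is not a local minimizer.*

I do not compute the interval in Theorem 2, and I do not determine the optimum for $N_S>N_L$.

### Method

From Hales I take truncated areas, deletion of edges, cancellation of bulges, and the use of Euler's formula. Attaching circular segments to a polygon is the classical device of Steiner.

The new ingredient is a form of the isoperimetric inequality, Lemma 4, that splits into terms belonging to single edges and vertices. After corners are cut suitably, it is exact for every cell of every square–triangle foam. Square–triangle tilings play an analogous role in the different problem of packing discs of two sizes [LH, F].

The numerical steps are evaluations of elementary functions and bounds for explicit functions of one variable. Tabulated values are rounded. In Sections 2–6 we take $a=a_*$.

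## 2. Reduction to a regular foam

Set
$$\Delta=1/r,\qquad P=1+\Delta,\qquad w=\tfrac1{\sqrt2}-\tfrac{c_0}2,\qquad x_0=\tfrac14(a-c_0^2).$$
Then $\mu=2Pa$ and $w+Pc_0/2=\cos\frac\pi{12}$. Numerically,
$$r=0.6520108,\quad P=2.5337168,\quad c_0=0.3375056,\quad w=0.5383540,\quad x_0=0.0050161 .$$

Each cell has type L or S. Put $(p,B)=(1,A)$ for type L and $(p,B)=(P,a)$ for type S. Let $\psi(V)=2p\min(V,B)$, according to type. We shall prove, for cells of arbitrary areas, that
$$\operatorname{Per}(E)-\sum_i\psi(|E_i|)\ge0. \tag{1}$$

Least-perimeter clusters with prescribed areas exist. Their boundary consists of finitely many circular arcs or segments meeting in threes at 120° ([Mo], [Ma, Ch. 29–30]), and it is connected [MN, Theorem 1.1].

The least perimeter tends to infinity with the total area. It is lower semicontinuous in the areas, as one sees by discarding vanishing cells, rescaling, and adding small discs. So, for a fixed list of types, the left side of (1) has a minimizer. It suffices to treat a nonempty minimizer.

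A *face* is a component of the complement of the boundary. Every bounded face belongs to a cell, since otherwise we could give it to a neighbour. It inherits the type of that cell. We give the unbounded face type L. Edges then have types LL, LS, SS, and vertices have types LLL, LLS, LSS, SSS. Since $\psi$ is subadditive, it suffices to prove $\operatorname{Per}(E)\ge\sum_F\psi(|F|)$, summed over bounded faces.

An edge has length $l$ and chord length $c$. Viewed as a *side* of a face, it has a half-angle $\theta$ and an area $x$ between arc and chord. Both are positive when the edge bulges out of that face. Thus
$$l=\frac{c\,\theta}{\sin\theta},\qquad x=c^2\beta(\theta),\qquad \beta(\theta)=\frac{\theta-\sin\theta\cos\theta}{4\sin^2\theta}.$$

Giving a bounded face $F$ to a neighbour shows that each of its edges has $l\le\psi(|F|)$. Pushing an edge slightly into a face shows that its curvature is at most $2p$, the Lipschitz constant of the nondecreasing function $\psi$. Hence
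$$l\le 2p|F|,\qquad l\le\sqrt3,\qquad l<0.679\ \text{ on LS and SS edges},\qquad \theta\le pl. \tag{2}$$
Since $P\mu<\sqrt3$, every edge has $|\theta|\le\sqrt3$ and $c\ge0.569\,l$. In this range,
$$|x|\le \frac{l^2}{2\pi},\qquad |x|\le\frac{lc|\theta|}{6},\qquad x^2\le \frac{c\,l^2(l-c)}{6}. \tag{3}$$
The first bound is Dido's inequality. The second follows from the Taylor estimate
$$\tfrac23\theta^2\sin\theta-(\theta-\sin\theta\cos\theta)\ge\theta^5\big(\tfrac1{45}-\tfrac{\theta^2}{140}\big)\ge0\qquad(0\le\theta\le\sqrt3).$$
The third follows from the second and $l-c\ge c\theta^2/6$.

The chords of a face form a closed polygon, possibly self-intersecting. Its turning angle at a corner is $\alpha=\pi/3+\theta+\theta'$, where $\theta,\theta'$ belong to the two adjacent sides. These angles sum to $\pi$ around a vertex and to $2\pi$ around a bounded face.

## 3. Localizing the isoperimetric inequality

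**Lemma 4.** *Let $B,R>0$ and $K=\pi R/(2B)$. Suppose that $\sigma=(\pi R^2-B)/(2\pi R)$ lies in $(0,R/4)$. For $\Lambda>0$ and $T\in\mathbb R$ put*
$$\mathcal E=R\Lambda-T+K\frac{(T-\sigma\Lambda)^2}{\Lambda}.$$
*Then $\mathcal E\ge0$. If moreover $\Lambda^2\ge4\pi(V+T)$, then*
$$\mathcal E\ge2\min(V,B)+(\pi R^2-B)\min\Big(1,\frac{\Lambda}{4\pi\sigma}\Big).$$

*Proof.* Write $\zeta=T-\sigma\Lambda$ and $\Lambda=2\pi t$. Minimizing over $\zeta$ gives $\mathcal E\ge R\Lambda/2$.

For $0\le u\le2$ the hypothesis gives
$$2\min(V,B)+(2-u)(B-V)_+\le(2-u)B+u(\pi t^2-T).$$
Subtract this from $\mathcal E$ and minimize over $\zeta$:
$$\mathcal E-2\min(V,B)-(2-u)(B-V)_+\ \ge\ 2\pi Rt+2\pi\sigma t(u-1)-(u-1)^2\frac{\pi t}{2K}-(2-u)B-u\pi t^2. \tag{4}$$
If $t\ge R/2$, take $u=R/t$. The right side is then exactly $2\pi\sigma R=\pi R^2-B$.

If $t\le R/2$, take $u=2$. The right side is $2\pi\sigma R+\pi(t-2\sigma)(R-2t)$. This is at least $2\pi\sigma R$ for $t\ge2\sigma$, and at least $\pi Rt$ for $t\le2\sigma$. ∎

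We will apply the lemma to an auxiliary curve built from each face. For the cells of a square–triangle foam, this curve is a circle.

### Parameters

Divide the S faces into class S₄, with at most four sides, and class S₅, with at least five. Assign radii as follows, and put $\Gamma_F=p(\pi R^2-B)$. We write $\Gamma$ for the value in class L.

| class | $R^2$ (exact) | $\sigma$ | $K$ | $\Gamma_F$ |
|---|---|---|---|---|
| L | 0.306 | 0.027420 | 1.00334 | 0.0953020 |
| S₄ | $c_0^2/2$ | 0.029980 | 2.79810 | 0.1139030 |
| S₅ | 0.054 | 0.024431 | 2.72455 | 0.0903812 |

For a chord at distance $h$ from the centre of a circle of radius $R$, define
$$\varphi=\arccos\frac hR,\quad m=\sqrt{R^2-h^2},\quad q=q_R(h)=R^2\varphi-hm,\quad b=\frac q{4m^2},\quad\kappa=\frac{\varphi}{\sin\varphi}.$$
An arc of half-angle $\varphi$ over a chord of any length $y$ has length $\kappa y$ and cuts off area $by^2$. Moreover,
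$$R\kappa y-by^2=hy+q-b(y-2m)^2. \tag{5}$$
Assign a number $h$ to each side:

| face, neighbour | $h$ | $m$ | $q$ | $b$ | $\sigma\kappa$ | $pK/\kappa$ |
|---|---|---|---|---|---|---|
| L, L | $1/2$ | 0.236643 | 0.0169455 | 0.075650 | 0.028333 | 0.9710 |
| L, S | $w$ | 0.127181 | 0.0025197 | 0.038944 | 0.027667 | 0.9944 |
| S₄, L | $c_0/2$ | 0.168753 | 0.0162549 | 0.142699 | 0.033299 | 6.3829 |
| S₄, S | $1/(2P)$ | 0.134211 | 0.0075313 | 0.104529 | 0.031839 | 6.6756 |
| S₅, L | $c_0/2$ | 0.159758 | 0.0139737 | 0.136876 | 0.026938 | 6.2609 |
| S₅, S | $1/(2P)$ | 0.122709 | 0.0058255 | 0.096721 | 0.025738 | 6.5526 |

### Cutting corners

We use three definitions.

- An LL or LS edge is *regular* if $|\theta|\le\pi/4$ and $0.15\le c\le c_{\max}$. Here $c_{\max}=0.8$ for LL edges and $c_{\max}=0.5$ for LS edges. Otherwise it is *irregular*.
- A vertex is *good* if it has type LLL or LLS and its three edges are regular. Its angles $\alpha$ then lie in $[-\pi/6,5\pi/6]$.
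- A *square* is a four-sided S face whose four vertices are good.

Put $\lambda=\frac12(w^2+c_0^2/4-0.306)=0.0061513$. We cut every corner at a good vertex, except the corners of squares. To cut a corner, shorten each of its two chords by
$$d=\sqrt{\rho^2-h^2}-m$$
and join the new endpoints by a segment. The radius $\rho$ is chosen as follows.

| corner | $\rho^2$ | $d$ |
|---|---|---|
| L, at an LLL vertex | $1/3$ | 0.052032 |
| L, at an LLS vertex | $R^2+2\lambda$ | 0.024704 on LL, 0.041572 on LS |
| S₄ | $R^2+2\lambda/P$ | 0.013821 |
| S₅ | $R^2+2\lambda/P$ | 0.014535 |

Let $\tilde c>0$ be the remaining length of a chord. Let $\nu\in\{0,1,2\}$ be the number of its ends that are cut in the given face. A new segment has length
$$c_v(\alpha)=\sqrt{d^2+d'^2+2dd'\cos\alpha}\ \ge\ 0.258\,(d+d').$$

The *model corner* has its vertex at distance $\rho$ from the origin and its sides at distances $h,h'$. Its turning angle is $\alpha_0=\arccos(h/\rho)+\arccos(h'/\rho)$. Its new segment is a chord of the circle of radius $R$, with half-angle $\varphi_v=(\alpha_0-\varphi-\varphi')/2$. This defines constants $h_v,q_v,b_v,\kappa_v$ for the new segment.

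### The auxiliary curve

Replace each side of the cut polygon by the outward arc with its assigned half-angle $\varphi$ or $\varphi_v$. There is one exception. On the S side of an LS edge with $\theta>\pi/4$, keep the original edge.

The resulting closed curve has length $\Lambda$ and signed area $|F|+T$, where
$$\Lambda=\sum_{\rm sides}\kappa\tilde c+\sum_{\rm cuts}\kappa_vc_v,\qquad T=\sum_{\rm sides}(b\tilde c^2-x)+\sum_{\rm cuts}\big(b_vc_v^2-\tfrac12dd'\sin\alpha\big).$$
An exceptional side contributes $l$ to $\Lambda$ and $0$ to $T$.

The isoperimetric inequality holds for the signed area of any closed rectifiable curve. So for bounded faces Lemma 4 gives
$$p\mathcal E_F\ge\psi(|F|)+\Gamma_F-\tau_F,\qquad \tau_F=\Gamma_F\Big(1-\frac\Lambda{4\pi\sigma}\Big)_+. \tag{6}$$
For the unbounded face, define $\Lambda$ and $T$ by the same sums and use only $\mathcal E_F\ge0$.

**Lemma 5.** *If $\tau_F>0$, then every edge of $F$ has $l\le0.06$, and $\tau_F\le0.003\,n$, where $n$ is the number of sides of $F$.*

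*Proof.* Let $\ell$ be the perimeter of $F$. By (2) and the isoperimetric inequality, each edge has $l\le p\ell^2/(2\pi)$. Hence $n\ge2\pi/(p\ell)$.

Only chords of length at least 0.15 are cut. With the lower bound on $c_v$, this gives $\Lambda\ge0.48\sum c$ for type L and $\Lambda\ge0.8\sum c$ for type S. The hypothesis gives $\Lambda<0.345$ and $\Lambda<0.377$, respectively.

From $c\ge0.569\,l$ we now get $l\le0.28$ for every edge. Since $|\theta|\le Pl$, this implies $c\ge0.91\,l$, and repeating the argument gives $l\le0.11$. So nothing is cut, $\Lambda\ge0.98\,\ell$, and $\ell\le0.385$. Therefore $l\le0.06$ and $n>6$. In particular $F$ is not in class S₄, and
$$\frac{\tau_F}n\le\Gamma_F\Big(1-\frac\Lambda{4\pi\sigma}\Big)\frac{p\Lambda}{1.96\,\pi}\le\frac{p\sigma\Gamma_F}{1.96}<0.003.\qquad∎$$

### Splitting into edges and vertices

A cut contributes
$$\chi(\alpha)=b_vc_v^2-\sigma\kappa_vc_v-\tfrac12dd'\sin\alpha$$
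to $T-\sigma\Lambda$. We pass its model value to the two adjacent sides, by writing $\chi(\alpha_0)=-o-o'$.

In S faces take $o=o'$. This is $0.000328$ in class S₄ and $0.000298$ in class S₅. In L faces take
$$o=\tfrac12q-\sigma\kappa m=0.001768\ \text{ on LL sides},\qquad o=\tfrac12(q+x_0)-\sigma\kappa m=0.000249\ \text{ on LS sides}.$$
These choices satisfy $\chi(\alpha_0)=-o-o'$ exactly. Indeed, for the regular hexagon of area $A$ and for the large cell of the (4;8) tiling, the auxiliary curve is the circle of radius $R$. So $T-\sigma\Lambda=0$ for these cells. Each of their sides contributes $2o$ to this sum, and all their corners are model corners.

Thus $T-\sigma\Lambda=\sum\zeta_e+\sum\zeta_v$, where
$$\zeta_e=b\tilde c^2-\sigma\kappa\tilde c-x-\nu o,\qquad\zeta_v=\chi(\alpha)-\chi(\alpha_0).$$
On an exceptional side, $\zeta_e=-\sigma l$. Apply (5) and the Cauchy–Schwarz inequality $(\sum\zeta_j)^2/\sum\Lambda_j\le\sum\zeta_j^2/\Lambda_j$, where the $\Lambda_j$ are the lengths of the arcs. We obtain
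$$p\mathcal E_F\le\sum_{\rm sides}W+\sum_{\rm corners}C. \tag{7}$$
Here
$$W=p\Big[hc+x-b(\tilde c-2m)^2+\frac{K\zeta_e^2}{\kappa\tilde c}\Big],$$
except that $W=P[(R+K\sigma^2)l-q]$ on an exceptional side. An uncut corner has $C=p(q+q')/2$. A cut corner has
$$C=p\Big[\frac{q+q'}2+f(\alpha)+\frac{K\zeta_v^2}{\kappa_vc_v}\Big],\qquad f(\alpha)=h_vc_v+q_v+\tfrac12dd'\sin\alpha-hd-h'd'.$$

Define the *balances* of an edge and of a vertex by
$$D_e=l-\sum_{\text{2 sides}}W-\Delta x_0\mathbf 1_{\rm LS},\qquad D_v=\frac\Gamma2-\sum_{\text{3 corners}}C+\Delta x_0\mathbf 1_{\rm LLS\ or\ LSS}.$$
The terms $\Delta x_0$ cancel in the total, because each LLS or LSS vertex meets exactly two LS edges. By Euler's formula, half the number of vertices is one less than the number of bounded faces. Summing (6) and (7) therefore gives
$$\operatorname{Per}(E)-\sum_F\psi(|F|)\ \ge\ \sum_eD_e+\sum_vD_v+\sum_F(\Gamma_F-\Gamma-\tau_F). \tag{8}$$
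It remains to show that the right side is nonnegative.

## 4. Vertices

**Lemma 6.** *At a cut corner, $C\le\frac p2\big[q_\rho(h)+q_\rho(h')-(\rho^2-R^2)\alpha\big]$.*

*Proof.* Computing areas in the model corner shows that equality holds at $\alpha_0$. Computing the power of its vertex with respect to the circle of radius $R$ gives
$$\rho^2-R^2=\frac{2h_vdd'\sin\alpha_0}{c_v(\alpha_0)}-dd'\cos\alpha_0=-2f'(\alpha_0).$$
Put $y=\alpha-\alpha_0$. We must show that $f$ lies below its tangent at $\alpha_0$ by at least $K\zeta_v^2/(\kappa_vc_v)$.

We have $|c_v'|\le\min(d,d')$, and so $|\chi'|\le\sigma\kappa_v\min(d,d')+dd'/2$. With the lower bound on $c_v$, the required gap is at most $0.0003\,y^2$ in L faces and $0.00012\,y^2$ in S faces.

If $d=d'$, then $c_v=2d\cos(\alpha/2)$, and $-f''\ge0.129\,h_vd-d^2/4$ on $[-\pi/6,5\pi/6]$. The gap is therefore at least $0.0015\,y^2$ at an LLL vertex, and at least $0.00018\,y^2$ in an S face.

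For an L corner at an LLS vertex, $\alpha_0=\pi/4$ and $\varphi_v=0.05568$. Put $\omega=\alpha_0-\varphi_v$. The inequality $c_v\le(c_v^2+c_v(\alpha_0)^2)/(2c_v(\alpha_0))$ shows that the gap is at least
$$\frac{dd'}{2\sin\varphi_v}\big[\cos\omega\,(1-\cos y)-\sin\omega\,(y-\sin y)\big].$$
For $|y|\le1.84$ we have $1-\cos y\ge0.37y^2$ and $y-\sin y\le0.26y^2$. So the gap is at least $0.0009\,y^2$. ∎

**LLL vertices.** At a good LLL vertex, Lemma 6 and $\sum\alpha=\pi$ give $\sum C\le\frac12(\pi R^2-\sqrt3/2)=\Gamma/2$. Thus $D_v\ge0$. At any other LLL vertex, $D_v=\Gamma/2-3q>-0.0032$.

**Good LLS vertices.** The chord polygon of the large cell of the (4;8) tiling is inscribed in the circle with $\rho^2=R^2+2\lambda$, and has area $A+4x_0$. Hence
$$4\big(q_\rho(\tfrac12)+q_\rho(w)\big)=\Gamma+2\pi\lambda-4x_0 .$$
Let $\alpha$ and $C_S$ belong to the S corner. Applying Lemma 6 to the two L corners gives
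$$D_v\ge\Gamma/4+Px_0+\lambda(\pi/2-\alpha)-C_S .$$
For a square $F$ we have $C_S=\Gamma_F/4+Px_0$, and the four angles sum to $2\pi$. Therefore
$$\Gamma_F-\Gamma+\sum_{v\in F}D_v\ge0\qquad\text{for every square }F. \tag{9}$$
If the S face is not a square, Lemma 6 gives $C_S\le Pq_\rho(c_0/2)-\lambda\alpha$, and $\alpha$ cancels. Here $q_\rho(c_0/2)$ is $0.0201664$ in class S₄ and $0.0177630$ in class S₅.

**Other vertices.** Nothing is cut at these, so $D_v$ can be read from the tables. We divide it among the S corners at $v$. The shares of an S face that is not a square are bounded below as follows.

| vertex | share | S₄ | S₅ |
|---|---|---|---|
| good LLS | $\Gamma/4+Px_0+\lambda\pi/2-Pq_\rho(c_0/2)$ | −0.004899 | 0.001190 |
| other LLS | $\Gamma/2+\Delta x_0-q_{LL}-q_{LS}-Pq_{SL}$ | −0.005307 | 0.000473 |
| LSS | $\frac12(\Gamma/2+\Delta x_0-q_{LS}-Pq_{SL}-Pq_{SS})$ | −0.003722 | 0.001329 |
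| SSS | $\Gamma/6-Pq_{SS}$ | −0.003199 | 0.001123 |

The subscripts of $q$ give the face and then its neighbour.

## 5. Edges

For each end of an LS edge, put $s_i=m+d-c_0/2$. This is computed on the S side, with $d=0$ if that end is not cut. In class S₄, $s_i$ is $0$ at an uncut end and $0.013821$ at a cut end. In class S₅ the values are $-0.008995$ and $0.005540$.

**Lemma 7.**

1. *An LL edge with two good ends has $D_e\ge0$, with equality only if it is straight and $\tilde c=2m$. Any other regular LL edge has $D_e\ge-0.0002$. An irregular LL edge has $D_e\ge0.01$.*
2. *An SS edge has $D_e\ge-0.0002$.*
3. *An edge of a square has $D_e\ge0$, with equality only if $(c,x)=(c_0,x_0)$ on the S side. Any other regular LS edge has $D_e\ge-\sum_{i=1}^2(1.34s_i^2+10^{-6})$. An irregular LS edge has $D_e\ge0.005$.*
4. *If $l\le0.06$, the applicable bound improves by $0.009$.*

### LL edges

The terms linear in $x$ cancel. With $Z=b\tilde c^2-\sigma\kappa\tilde c-\nu o$, inequality (3) gives
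$$D_e\ge\Big(1-0.324\frac{c\,l^2}{\tilde c}\Big)(l-c)+2b(\tilde c-2m)^2-1.942\frac{Z^2}{\tilde c}.$$

Suppose the edge is regular. Then $c/\tilde c\le3.27$ and $l\le0.889$, so the first coefficient exceeds $0.16$. Also $Z=Z_1+(2-\nu)o$, where
$$Z_1=(\tilde c-2m)\big(b(\tilde c+2m)-\sigma\kappa\big).$$
On $0.045\le\tilde c\le0.8$ we have $1.942Z_1^2/\tilde c\le0.0113(\tilde c-2m)^2$. This settles the case $\nu=2$. Otherwise use $Z^2\le2Z_1^2+8o^2$ to get
$$D_e\ge0.128(\tilde c-2m)^2-0.000049/\tilde c .$$
This is positive for $\tilde c\le0.25$ and exceeds $-0.0002$ for $\tilde c\ge0.25$.

If the edge is irregular, nothing is cut, and
$$D_e\ge(1-0.324\,l^2)(l-c)+0.151(c-2m)^2-0.0112\,c\,(c-\sigma\kappa/b)^2,$$
where $2m=0.4733$ and $\sigma\kappa/b=0.3745$. The first term is nonnegative by (2). The other two sum to more than $0.025$ for $c\le0.06$, more than $0.015$ for $c\le0.15$, and more than $0.012$ for $0.8\le c\le\sqrt3$.

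In the remaining case $|\theta|>\pi/4$ and $c\le0.8$, so $\pi/4<l\le1.406$ by (2). The first term then exceeds $0.027$, and the others sum to more than $-0.002$.

### SS edges

For the two sides $j=1,2$ put $V_j=PK_j/\kappa_j$ and $Z_j=b_jc^2-\sigma_j\kappa_jc$. The table gives
$$V_1+V_2\le13.36,\qquad 2|V_1Z_1-V_2Z_2|/c\le0.129(0.686-c).$$
Hence $D_e\ge X+Y_1+Y_2$, where
$$X=l-c-13.36\frac{x^2}c-0.129(0.686-c)|x|,\qquad Y_j=Pb_j(c-2m_j)^2-V_j\frac{Z_j^2}c .$$
With rounded coefficients, the cubic $Y_j$ is one of
$$0.2648(c-0.2684)^2-0.0729\,c\,(c-0.3046)^2,\qquad 0.2451(c-0.2454)^2-0.0613\,c\,(c-0.2661)^2 .$$
On $[0,0.679]$ both exceed $-0.00005$. Both exceed $0.0066$ for $c\ge0.45$, and $0.008$ for $c\le0.06$. We bound $X$ using (3).

- If $l\le0.6$, then $X\ge3.3x^2/c-0.129(0.686-c)|x|\ge-0.00007$.
- If $l\ge0.6$ and $c\ge0.45$, then $X\ge-0.027(l-c)-0.0023\ge-0.009$.
- If $l\ge0.6$ and $c\le0.45$, then $y=c/l\in[0.569,0.75]$, and $X\ge l(1-y-0.157/y)-0.0066>0.01$.

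This proves the claims for SS edges.

### LS edges

Take $\theta$ and $x$ on the S side. By (2), $\theta>-0.68$.

**The exceptional case $\theta>\pi/4$.** Nothing is cut. We have $l\ge1.1107c$ and $0.1426c^2\le x\le0.197c$. On the L side, $\zeta_e^2\le x^2+(0.0277c)^2$, so $W\le0.5392c-0.8x$. The coefficient $P(R+K\sigma^2)$ is below $0.6111$ in class S₄ and below $0.593$ in class S₅. Accordingly,
$$D_e\ge0.114c^2-0.1073c+0.0334\qquad\text{or}\qquad D_e\ge0.114c^2-0.0872c+0.0277 .$$
Both quadratics exceed $0.008$. By (2), this case cannot occur when $l\le0.06$.

**A general bound for $\theta\le\pi/4$.** The arc of radius $r$ over the chord $c$ has half-angle $\theta_c=\arcsin(c/2r)<0.55$ and bulge
$$\bar x(c)=r^2(\theta_c-\sin\theta_c\cos\theta_c).$$
Let $g(c)$ be the value of $l-\Delta x$ on that arc. Put
$$z=x-\bar x(c),\qquad\delta=c-c_0,\qquad s=s_1+s_2,\qquad G=3.86/c^3.$$
We claim that
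$$l-\Delta x\ge g(c)+Gz^2. \tag{10}$$

At fixed $c$ we have $dl/dx=2\sin\theta/c$ and $d^2l/dx^2=2J(\theta)/c^3$, where $J=\cos\theta/\beta'(\theta)$. The function $J$ is even and decreasing on $[0,\pi/2]$, and $J(0.68)>3.86$. This proves (10) for $|\theta|\le0.68$. For $0.68\le\theta\le\pi/4$, concavity of $dl/dx$ gives
$$l-\Delta x-g(c)\ \ge\ \frac{z^2}{c^3}\,\frac{\sin\theta-\sin\theta_c}{\beta(\theta)-\beta(\theta_c)}\ \ge\ \frac{z^2}{c^3}\,\frac{\sin\frac\pi4-\sin0.55}{\beta(\frac\pi4)-\beta(0.55)}\ \ge\ 3.9\frac{z^2}{c^3}.$$

Next, $g'=\cos\theta_c$ and $g(c_0)=c_0\cos\frac\pi{12}+\Delta x_0$. The function $-g''=\tan\theta_c/(2r)$ is increasing and convex. Taylor's formula therefore gives
$$g(c)\ge c\cos\tfrac\pi{12}+\Delta x_0-k_1\delta^2,$$
with $k_1=0.103$ for $c\le c_0$, $k_1=0.122$ for $c\le0.5$, and $k_1=0.147$ for $c\le0.679$.

On the S side, $\tilde c-2m=\delta-s$. Substituting into the definition of $D_e$ yields
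$$D_e\ge0.346(\delta-s)^2-k_1\delta^2+b_L(\tilde c_L-2m_L)^2+H,\qquad H=Gz^2-u(z+Z_L)^2-v(z-Z_S)^2. \tag{11}$$
Here $u=0.9944/\tilde c_L$ and $v=6.383/\tilde c_S$, where $\tilde c_L\ge c-0.0832$ and $\tilde c_S\ge c-0.0291$. With the constants of the respective sides,
$$Z_L=b\tilde c^2-\sigma\kappa\tilde c-\nu o+\bar x(c),\qquad Z_S=b\tilde c^2-\sigma\kappa\tilde c-\nu o-\bar x(c).$$
These are explicit functions of $c$ alone. When $G>u+v$, minimizing over $z$ gives
$$-H\le uZ_L^2+vZ_S^2+\frac{(uZ_L-vZ_S)^2}{G-u-v}\le\frac{G}{G-u-v}\big(uZ_L^2+vZ_S^2\big). \tag{12}$$

**Chords with $c\le0.25$.** Since $s\ge-0.018$, the first two terms of (11) sum to at least
$$0.346(c_0-c-0.018)^2-0.103(c_0-c)^2 .$$
This decreases in $c$. It exceeds $0.0153$, $0.0063$ and $0.00088$ at $c=0.06$, $0.15$ and $0.25$, respectively.

If $c<0.15$, nothing is cut, $|Z_L|\le0.0277c$ and $|Z_S|\le0.0333c$. Then (12) gives $-H\le0.0083c$. So $D_e>0.005$, and $D_e>0.014$ if $c\le0.06$.

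If $0.15\le c\le0.25$, then
$$|Z_L|\le0.003,\quad|Z_S|\le0.0033,\quad u\le14.9,\quad v\le52.8,\quad (u+v)/G\le0.142 .$$
So $-H\le0.00083$ and $D_e>0$.

**Chords with $c>0.5$.** Nothing is cut, so $s\le0$. We have
$$0\le Z_L\le0.127\delta,\qquad-0.001\le Z_S\le0.0045,\qquad c^2(G-u-v)\ge0.67 .$$
It follows that $c\,|uZ_L-vZ_S|\le0.18\delta$. The first bound in (12) gives $-H\le0.092\delta^2$. Hence
$$D_e\ge0.107\delta^2+0.0389(c-0.2544)^2>0.005 .$$

**Chords with $0.25\le c\le0.5$.** Apply
$$u(z+Z)^2\le \frac{z^2}{1/u-1/U}+UZ^2$$
with $U=7.5$ on the L side, and the same inequality for $v$ with $U=34$ on the S side. The two coefficients of $z^2$ sum to at most $7.38/(c-0.217)$. This is less than $G$, because $1.912c^3<c-0.217$ at both endpoints and hence throughout. So
$$H\ge-7.5Z_L^2-34Z_S^2,\qquad\text{strictly if }z\ne0.$$

We have $Z_L(c_0)=0$ if both ends are cut on the L side, and $|Z_L(c_0)|\le0.00012$ in every case. Also $|Z_L(c)-Z_L(c_0)|\le0.078|\delta|$; by convexity of $Z_L$, this need only be checked at the endpoints. Thus
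$$7.5Z_L^2\le0.051\delta^2+2\cdot10^{-6},$$
and the constant can be omitted for an edge of a square.

The pairs $(s,Z_S(c_0))$ are as follows. The entry $(0,0)$ is exact.

| | $\nu=0$ | $\nu=1$ | $\nu=2$ |
|---|---|---|---|
| S₄ | (0, 0) | (0.013821, −0.001172) | (0.027641, −0.002289) |
| S₅ | (−0.017990, 0.001484) | (−0.003455, 0.000263) | (0.011080, −0.000900) |

The difference quotient of $Z_S$ at $c_0$ is
$$M=b(c+c_0-2\nu d)-\sigma\kappa-\frac{\bar x(c)-x_0}{\delta},$$
which lies in $[0,0.022]$. Therefore $Z_S=M\delta-\gamma s$ with $0\le\gamma\le0.085$. For either sign of $s\delta$, (11) now gives
$$D_e\ge0.156\delta^2-0.692|s\delta|+0.1s^2-2\cdot10^{-6}\ge-0.67s^2-2\cdot10^{-6}.$$
Since $s^2\le2s_1^2+2s_2^2$, this is the stated bound.

For an edge of a square, $s=0$ and the constant is absent. Then $D_e\ge0$, with equality only if $\delta=z=0$. This completes the proof of Lemma 7. ∎

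## 6. Proof of Theorem 1

### Part (a)

Redistribute the terms on the right of (8) as follows.

- Every edge of length at most $0.06$ gives $0.003$ to each adjacent face. By Lemma 5 this covers all the $\tau_F$.
- Every irregular LL edge gives $0.005$ to each end. Every irregular LS edge gives $0.0025$ to each end.
- Every regular LL edge takes $0.0002$ from each end that is not good.
- Every SS edge takes $0.0001$ from each end.
- Every regular LS edge that is not an edge of a square takes $1.34s_i^2+10^{-6}$ from its $i$-th end.

By Lemma 7, all edges now have nonnegative balance. Good LLL vertices and the vertices of squares are unaffected, so (9) still holds. Any other LLL vertex meets an irregular edge, so its balance exceeds $-0.0032+0.005-0.0004>0$.

It remains to treat the S faces that are not squares. A transfer along an LS or SS edge is divided equally among the S corners bordering that edge at the vertex. A transfer along an LL edge at an LLS vertex goes to the S corner there. The shares from Section 4 are now at least:

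| vertex | S₄ | S₅ |
|---|---|---|
| good LLS | −0.00542 | 0.00110 |
| other LLS | −0.00310 | 0.00250 |
| LLS with an irregular LL edge | −0.00040 | 0.00250 |
| LSS | −0.00378 | 0.00116 |
| SSS | −0.00330 | 0.00102 |

A face in class S₅ has $\Gamma_F-\Gamma>-0.00493$, and its corners contribute at least $5\cdot0.00102$. Its total is positive.

A face in class S₄ has $\Gamma_F-\Gamma>0.0186$. There are three cases.

- It has at most three corners. They cost at most $3\cdot0.00542$.
- It has four corners, of which at most two are good. They cost at most $2\cdot0.00542+2\cdot0.00378=0.0184$.
- It has four corners, of which exactly three are good. Then all its sides are regular LS edges, so the fourth vertex has an irregular LL edge. The cost is at most $3\cdot0.00542+0.0004$.

In each case the total is positive. This proves (1), and hence the inequality in (a).

For the upper bound, take a nearly square patch of the (4;8) tiling with $N_S$ cells of each size. Add a nearly round patch of $N_L-N_S$ regular hexagons.

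### Part (b)

Let **T** be a periodic tiling whose generators have types and arbitrary areas. The translates over an $n\times n$ block of the lattice form a cluster of perimeter $n^2\operatorname{Per}(\mathbf T)+o(n^2)$. For unbounded generators this uses dominated convergence, since the interfaces between a fundamental domain and its translates have finite total length. So (1) holds for periodic tilings.

Square–triangle foams attain equality, by the count in Section 1.

Conversely, suppose that the areas are $A$ and $a$ and that equality holds. Then **T** minimizes the left side of (1) among periodic tilings, and it still does so after passing to any sublattice. By [NNP, Theorem 2.1], a periodic tiling of least perimeter for its lattice and areas has bounded cells. These have finitely many simply connected components, bounded by finitely many circular arcs meeting in threes at 120°.

Pass to a sublattice for which no cell touches its own translates. The comparisons leading to (2) then apply. So does (8), since on a torus there are exactly twice as many vertices as faces.

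Equality and the strict inequalities in part (a) force every S face to be a square and every vertex to be good. They also force $D_e=0$ for every edge. By Lemma 7, each S face is the curvilinear square of area $a$, and each LL edge is straight with $\tilde c=2m$.

Prolong the LL edges to the centres of the S faces. We obtain a straight network whose nodes have three angles of 120° or four angles of 90°. The length of each edge is a sum of two contributions: $1/(2\sqrt3)$ from each triple end and $1/2$ from each quadruple end.

Centre a unit triangle or a unit square at each node, with sides perpendicular to the edges. These tiles match side to side and close up around each face, so they tile the plane. The faces of **T** are therefore those of a square–triangle foam. They have areas $A$ and $a$, so each cell is a single face.

### Part (c)

Suppose that an area-preserving modification in some ball saves length $\varepsilon>0$. The cells inside a ball of large radius $n$ form a cluster of perimeter $\sqrt3N_L+\mu N_S+O(n)$. This cluster contains at least $\gamma n^2$ disjoint copies of the relevant patch, for some $\gamma>0$. Modifying all of them saves $\gamma\varepsilon n^2$, which contradicts (a). ∎

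## 7. The (4;8) and (3;9) tilings

### Proof of Theorem 2

Let $a$ be near $a_*$, and define all constants by the same formulas, with $A=1-a$. For a small $\eta>0$, put
$$\psi^\eta_L(V)=(2A-\eta)\min(V/A,1),\qquad\psi^\eta_S(V)=(\mu+\eta)\min(V/a,1).$$
It suffices to prove (1) with $\psi^\eta$ in place of $\psi$, because $\eta$ cancels when the two numbers of cells agree.

Take a minimizer of this new functional. It satisfies (2) up to factors $1+O(\eta+|a-a_*|)$. Repeat Sections 3–6, still writing $\psi=2p\min(V,B)$, but replace $K$ by $(1+\varepsilon_0)K$ in L faces. Here $\varepsilon_0>0$ is small and fixed first.

All numerical bounds on coefficients hold with room to spare on compact ranges, so they persist. The exact identities come from two sources.

- Those from the (4;8) tiling hold for every $a$. They are (9), the offsets at LLS corners, and the vanishing of $Z_L(c_0)$ and $Z_S(c_0)$ on squares.
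- Those from the regular hexagon acquire an error $O(|a-a_*|)$. They are the bound on $D_v$ at good LLL vertices and the offsets there. At these corners we now take $o=o'=-\chi(\alpha_0)/2$.

The total loss is at most $C_0|a-a_*|$ per LLL vertex, for a constant $C_0$.

On the other hand, each bounded L face now gains $\varepsilon(A-|F|)_+$, for some $\varepsilon>0$ independent of $a$ and $\eta$. To see this, use (4) with $t=\Lambda/2\pi$.

- If $t\ge2R/3$, then $2-u\ge\frac12$.
- If $2\sigma\le t\le2R/3$, then $u-1\ge\frac12$, so increasing $K$ gains a fixed positive amount.
- If $t<2\sigma$, use the unspent part of Lemma 7(4).

After decreasing $\varepsilon$, every S face that is not a square also has a surplus of at least $\varepsilon$.

Let $n_L,n_S$ be the numbers of bounded faces of each type. Let $n'$ be the number of S faces that are not squares, and $n_{LLL}$ the number of LLL vertices. We have shown that
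$$\operatorname{Per}(E)\ge\sum_F\psi(|F|)+\varepsilon\sum_{F\text{ of type L}}(A-|F|)_++\varepsilon n'-C_0|a-a_*|\,n_{LLL}.$$
Distinct squares have disjoint sets of vertices, so Euler's formula gives
$$n_{LLL}\le2(n_L+n_S)-4(n_S-n')=2(n_L-n_S)+4n'.$$
Fix a sufficiently small $\eta<\varepsilon/2$, and require $C_0|a-a_*|<\eta/2$. Then
$$\operatorname{Per}(E)\ge\sum_{\rm L}\big[\psi(|F|)+\varepsilon(A-|F|)_+-\eta\big]+\sum_{\rm S}\big[\psi(|F|)+\eta\big]\ge\sum_F\psi^\eta(|F|).$$
Subadditivity of $\psi^\eta$ finishes the proof of the inequality.

The periodic inequality and local minimality follow as in Section 6. Equality for a periodic tiling forces $n'=n_{LLL}=0$. The argument for Theorem 1(b) then identifies the (4;8) tiling. ∎

### Proof of Proposition 3

By [NNP, Theorem 1.2], the (3;9) tiling is the optimal double tiling only for small areas $a<0.063$. Its perimeter per period is
$$12^{1/4}+m_1\sqrt a,\qquad m_1=\sqrt{2(\pi-\sqrt3)}.$$
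The second term is the cost of inserting a Reuleaux triangle of area $a$ at a vertex of a honeycomb.

Arrange the same cells differently. Put half of the large cells in a plain honeycomb with hexagons of area $1-a$. Put the other half in a honeycomb with hexagons of area $1+a$, and insert a Reuleaux triangle at *every* vertex. These triangles are disjoint. There are two per hexagon, so the large cells again have area $1-a$ and all small cells are used. The perimeter per pair of cells is
$$12^{1/4}\,\frac{\sqrt{1-a}+\sqrt{1+a}}2+m_1\sqrt a\ <\ 12^{1/4}+m_1\sqrt a .$$

Now take an $n\times n$ block of the (3;9) tiling and divide it by a line in the area ratio $(1-a):(1+a)$. Fill the two parts with these two patterns, leaving strips of sufficiently large fixed width along the boundary and the line. This leaves $O(n)$ cells of each size unused, and the strips have exactly their total area. Cut the strips into these cells using total length $O(n)$.

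The saving is of order $n^2$, so for large $n$ this modification shortens the partition. ∎
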